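\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\demo{\noindent{\bf Proof \ }}
\def\fin{\hfill$\square$\medskip}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hut}{ht}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\ba}{{\mathbb A}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Qcal}{{\mathcal Q}}
\newcommand{\jj}{{\mathfrak j}}
\newcommand{\fa}{{\mathfrak a}}

\begin{document}

\begin{center}
{\bf SMOOTH PROJECTIVE CURVES, CONES AND ARITHMETICAL RANK}
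\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{\baselineskip}

{\small {\sc Abstract.} We study the number of polynomials needed to define the affine cone over a smooth projective variety in characteristic zero. The polynomials are not required to be homogeneous.
\begin{itemize}
\item We prove that the ideal of every smooth connected curve in $\bp^n$, $n\geq4$, has arithmetical rank $n-1$. So the cone over the curve is a set-theoretic complete intersection.
\item We deduce that the ideal of every smooth connected subvariety of $\bp^n$ of positive dimension and codimension at least $4$ has arithmetical rank at most $n-1$, with equality if the variety is irregular.
\item The main tool is a method for removing a component of too large dimension from a zero set without adding an equation.
\end{itemize}}

\section{Introduction}
In what follows $K$ is an algebraically closed field of characteristic zero and $S$ is the homogeneous coordinate ring of $\bp^n$. The arithmetical rank $\ara(I)$ of an ideal $I\subset S$ is the least number of polynomials generating $I$ up to radical. One has $\hut(I)\leq\cd(I)\leq\ara(I)$, where $\cd$ is the cohomological dimension, and $I$ is called a set-theoretic complete intersection (stci) if the three numbers agree.

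Morales \cite{mo} proved that $\ara(I)=\cd(I)$ for linearly joined unions of linear spaces, and for certain unions of toric varieties whose components are assumed to be stci. For irreducible varieties the comparison of these numbers is an old problem, already for curves. The ideal of a connected curve in $\bp^n$ has $\cd(I)=n-1$ by Hartshorne \cite{h1}, and $\ara(I)\leq n$ by Eisenbud--Evans \cite{ee}. Whether $n-1$ equations suffice is a question going back to the work of Kronecker; see \cite{h2}, \cite{hp}. Smooth affine curves are stci by Ferrand--Szpiro and Mohan Kumar \cite{mk}. In positive characteristic so are all affine curves \cite{cn}, and the projective curves having a cuspidal projection \cite{f2}, \cite{moh}. For projective curves in characteristic zero, the positive results that we have found in the literature concern special families, such as the arithmetically Cohen--Macaulay monomial space curves \cite{rv}. Our main result has no hypothesis on the degree, the genus or the depth.

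\begin{theorem}\label{main}
Let $C\subset\bp^n$ be a smooth connected curve, with $n\geq4$. Then
$$\ara(I(C))=\cd(I(C))=\hut(I(C))=n-1.$$
\end{theorem}

More generally it is asked whether $n-1$ equations suffice for any connected subvariety of $\bp^n$ of positive dimension (see \cite{v2}). This was verified for some Segre products by Singh--Walther \cite{sw} and Varbaro \cite{v1}, and for rational normal scrolls by B\u adescu--Valla \cite{bv}.

\begin{theorem}\label{higher}
Let $W\subset\bp^n$ be smooth and connected, of positive dimension and of codimension at least $4$. Then $\ara(I(W))\leq n-1$. If $H^1(W,\Ocal_W)\neq0$, then $\ara(I(W))=\cd(I(W))=n-1$.
\end{theorem}

Our equations are not homogeneous. So we do not prove that $C$ is an intersection of $n-1$ projective hypersurfaces. We do not settle the case $n=3$ either.

Here is the idea of the proof. We project the cone $X$ over $C$ along one of its own lines, and get a surface $Y\subset\ba^n$. In $\ba^n$ we may use $n-1$ equations, one more than the codimension of $Y$. These equations define the threefold $Y\times\ba^1\supset X$. We then perturb them by terms vanishing to high order on $X$, so that near $X$ the rest of the threefold disappears. The perturbation is the subject of Section 2. It requires a relation in the Jacobian of $C$, and to obtain this relation we attach some moving rational curves to the projection of $C$ (Section 3). Section 4 gives the equations of $Y$, and Sections 5 and 6 prove the theorems.

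Some ideas are borrowed. Separating a residual component by an idempotent, and the equations $py_i+f_i^L$ of Section 6, are modelled on \cite{mk} and on Barile--Terai \cite{bt}. The last step of the proof is a theorem of Boraty\'nski \cite{bo}.

\section{Removing a component}
A {\it system} is a tuple $G=(G',G_0)$ of $r+1$ elements of a ring, where $G'=(G_1,\dots,G_r)$. The words ``near $X$'' mean ``in a Zariski neighbourhood of $X$''. If $D$ is a smooth, affine, locally closed subvariety of an affine space, $B_D$ denotes the ring of functions on its formal neighbourhood. It is a regular noetherian ring.

\begin{definition}\label{simple}
Let $Z$ be a smooth locally closed subvariety of codimension $r$ of an affine space, and $D\subset Z$ a smooth connected affine divisor. A system $G$ is {\rm simple of order} $j\geq1$ along $D$ if in $B_D$ we have
$$(G')=(y_1,\dots,y_{r-1},yv),\qquad G_0\equiv\theta y^j\pmod{G'},$$
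where $y_1,\dots,y_{r-1},y$ generate the ideal $J$ of $Z$, $\theta$ is a unit, and $v|_Z$ has no zeros outside $D$. We fix such a presentation, and call $\pi=(\theta v^{-j})|_Z$ the {\rm polar part} of $G$.
\end{definition}

\begin{remark}\label{stable}{\rm
\begin{enumerate}
\item If $G'$ generates $J$ and $G_0\in J$, then $G$ is simple of order $1$ with $\pi=1$.
\item If $G$ is simple and $F\equiv G$ modulo $J\cdot(G)$, then $F$ is simple with the same order and polar part. Indeed $(F')$ is generated by elements $y_i+c_iy^j$ and $y(v+c_ry^{j-1})$ with $c_i\in J$, and modulo $(F')$ we have $F_0\equiv(1+c_0)\theta y^j$ with $c_0\in J$.
\end{enumerate}}
\end{remark}

\subsection{Formal deformations}
We consider the following hypotheses.
\begin{itemize}
\item[a)] $Z$ is smooth, affine and locally closed of codimension $r$, not necessarily connected, and $G$ vanishes on $Z$. We write $J\subset B_Z$ for the ideal of $Z$.
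\item[b)] The zero set on $Z$ of an element $t\in B_Z$ is a disjoint union of smooth connected divisors $D$. The tuple $G'$ generates $J$ along $Z_t$, and $G$ is simple along each $D$, of order $j_D$ and with polar part $\pi_D$.
\item[c)] $j$ is a common multiple of the $j_D$, $\Ncal$ is a line bundle on $Z$, and $\beta$ generates $\Ncal^j$ on $Z_t$. For each $D$ the section $\beta/\pi_D$ generates $\Ncal^j$ along $D$, and its restriction to $D$ is the $j_D$-th power of a section of $\Ncal^{j/j_D}$.
\end{itemize}
Lift $\Ncal$ to an invertible $B_Z$-module, and put
$$\tilde B=\prod_{i\geq0}\Ncal^i,\qquad \jj=(J,\Ncal)\subset\tilde B,\qquad N=2j,\qquad R=\tilde B/\jj^{N+1}.$$

\begin{lemma}\label{formal}
Under a), b), c) there is a system $\Phi$ in $R$ such that $\Phi\equiv G$ modulo $\Ncal R$ and $\jj^jR\subset(\Phi)$. Moreover $\Phi_0\equiv\tilde\beta$ modulo $(\Phi')R_t$, where $\tilde\beta\in\Ncal^jR_t$ has class $\beta$ modulo $\jj\Ncal^jR_t$.
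\end{lemma}

\demo The element $t$ is a nonzerodivisor of $R$. The $t$-adic completion $\hat R$ is a product indexed by the divisors $D$.

{\it Local solution.} In $B_D$ write $G=\Theta\cdot(y_1,\dots,y_{r-1},yv,\theta y^{j_D})$, where $\Theta$ is an invertible matrix with last column $(0,\dots,0,1)$. By c) and Hensel's lemma there is a generator $\sigma$ of $\Ncal^{j/j_D}$ over $B_D$ with $\sigma^{j_D}|_Z=\beta/\pi_D$. Put
$$\hat\Phi=\Theta\cdot(y_1,\dots,y_{r-1},\;yv-\sigma,\;\theta y^{j_D}).$$
The ideal generated by these elements contains $y^{j_D}$ and $\Ncal^j$, hence $\jj^N$. So $\hat R/(\hat\Phi)$ is a complete intersection on which $t$ is a nonzerodivisor, and its generic length is $j$.

Write $G_0=\sum_{i\geq1}\alpha_i^0G_i$ in $(B_Z/J^{N+1})_t$. Then $\hat\Phi_0-\sum\alpha_i^0\hat\Phi_i\in\Ncal\hat R_t$. We have $\jj\hat R_t=(\hat\Phi',\Ncal)$. So, if this difference lies in $\Ncal^l\hat R_t$ and has class zero modulo $\jj\Ncal^l\hat R_t$, we can push it into $\Ncal^{l+1}\hat R_t$ by changing the coefficients by elements of $\Ncal^l\hat R_t$. Modulo $\hat\Phi'$ we have $\hat\Phi_0\equiv\theta\sigma^{j_D}v^{-j_D}$. Hence the process stops at $l=j$, and gives
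$$\hat\Phi_0=\sum\hat\alpha_i\hat\Phi_i+\hat\beta,$$
with $\hat\alpha_i\equiv\alpha_i^0$ modulo $\Ncal$ and with $\hat\beta\in\Ncal^j\hat R_t$ of class $\beta$.

{\it Gluing.} Approximate $\hat\Phi_i$ $(i\geq1)$, $\hat\alpha_i$, $\hat\beta$ in the $t$-adic topology by $\Phi_i\in R$, $\alpha_i\in R_t$, $\tilde\beta\in\Ncal^jR_t$, keeping the congruences modulo $\Ncal$ and the class $\beta$. Put $\Phi_0=\sum\alpha_i\Phi_i+\tilde\beta$. For close approximations $\Phi_0\in R_t\cap\hat R=R$ and $\Phi\equiv\hat\Phi$ modulo $t$. Clearly $\Phi\equiv G$ modulo $\Ncal$.

{\it The ideal $(\Phi)$.} In $R_t$ it equals $(\Phi',\Ncal^j)$, so it contains $\jj^j$, and $R/(\Phi)$ has generic length $j$. Localize $R/(\Phi)$ at the generic point of a divisor $D$. This one-dimensional ring has the same generic length, and the same reduction modulo $t$, as the corresponding localization of $\hat R/(\hat\Phi)$. So its length modulo $t$ equals the multiplicity of $t$, and it is Cohen--Macaulay. Therefore $\jj^j\subset(\Phi)$ at this point too.

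Lift $\Phi$ to the regular ring $\tilde B$, whose Jacobson radical contains $\jj$. By Nakayama's lemma $\jj^N\subset(\Phi,t)$, and $\jj^j\subset(\Phi)$ holds at the points of $Z_t$ and at the generic points of the $D$. Suppose that a minimal prime $\mathfrak q$ of $(\Phi)$ does not contain $\jj$. A maximal ideal containing $\mathfrak q$ must then contain $t$. A minimal prime of $(\mathfrak q,t)$ has height at most $r+2$ and contains $(\jj,t)$, so it is the generic point of some $D$, a contradiction. Hence $(\Phi)$ is a complete intersection with radical $\jj$. It is unmixed, so it contains $\jj^j$.\fin

\subsection{From formal deformations to polynomials}
Let $A$ be a polynomial ring, $I,J\subset A$ radical ideals, $X=V(I)$ and $Z=V(J)\setminus X$. Let $G$ be a system in $I\cap J$ with $V(G)=V(IJ)$ near $X$, and assume a), b), c). Fix generators $\nu_1,\dots,\nu_p$ of $\Ncal^{-1}$. Below, $z$ runs over a fixed finite set of generators of $I$.

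\begin{lemma}\label{subst}
There are integers $M_0>h$ and $c$ such that, for $M\geq M_0$ and $u_1,\dots,u_p\in I^M$, there is a system $F\equiv G$ modulo $I^{M-h}$ with the following properties.
\begin{enumerate}
\item Near $X$, the set $V(F)$ is contained in the union of $X$ and of the zero set on $Z$ of the section $\sum u_i\nu_i$. This remains true, with the same $M_0$, after adjoining variables to $A$.
\item Suppose that $\Ncal$ is trivial, $p=1$, $\nu_1=1$, $u=u_1$ and $t\in A$, and fix lifts $\beta_z\in A_{tz}$ of $\beta$. Consider a map from $A$ to a discrete valuation ring which kills $F'$, such that $\val(t)=0$, $\val(z)=\val(I)=1$, and $IJ\subset(G')$ at its centre. Then
$$\val(J)\geq\val(u)-c,\qquad \val(F_0-\beta_zu^j)\geq(j+1)\val(u)-c.$$
\end{enumerate}
\end{lemma}

\demo Lift the $\nu_i$ over $B_Z$. The element $\sum U_i\nu_i$, with indeterminates $U_i$, defines a homomorphism $\bigoplus\Ncal^i\to B_Z[U]$. It takes generators of $\Ncal$ to linear forms $L_l(U)$. It takes a representative of $\Phi$ to a system $\Phi(U)=G+\sum_{\alpha\neq0}b_\alpha U^\alpha$. By Lemma \ref{formal},
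\begin{equation}\label{cert}
(J,L)^N\subset(\Phi(U))+(J,L)^{N+1}.
\end{equation}
We read the coefficients in $B_Z/J^{N+1}$, the ring of sections of $A/J^{N+1}$ outside $X$. By Deligne's formula, for some $h$ they are all represented by homomorphisms $I^h\to A/J^{N+1}$. Define $F$ by adding to $G$ lifts to $I^{M-h}$ of the elements $b_\alpha(u^\alpha)$. Writing each coefficient as $b(z^h)/z^h$, we get lifts $\Phi^z,L^z$ with coefficients in $z^{-h}A$ and with $\Phi^z(0)=G$. They do not depend on $u$, and
\begin{equation}\label{err}
F\equiv\Phi^z(u)\pmod{z^{-h}J^{N+1}}.
\end{equation}
The inclusion (\ref{cert}) lifts to finitely many identities in $A_z[U]$. In particular their denominators are bounded independently of $u$.

1. Take an irreducible component of $V(F)$ which meets $X$ and is not contained in it. Choose a discrete valuation of its function field centred on $X$, and $z$ with $a=\val(z)=\val(I)$. Put $\epsilon=\min\{\val(J),\val(L^z(u))\}$. By (\ref{cert}) and (\ref{err}) there is a constant $c_1$ such that
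$$N\epsilon\geq(N+1)\epsilon-c_1a.$$
So $\epsilon\leq c_1a$ or $\epsilon=\infty$. On the other hand $\val(L^z(u))\geq(M-h)a$. Also $(IJ)^e\subset(G)$ near $X$ for a fixed $e$, so
$$e(a+\val(J))\geq\val(G)\geq(M-h)a.$$
For $M_0$ large this forces $\epsilon=\infty$, which is the claim. Additional variables do not change $h$, $e$ or $c_1$.

2. We have $\val(J)+1\geq\val(G')\geq M-h$. By (\ref{err}) we also have
$$\val(J)+1\geq\val(G')\geq\min\{\val(u),(N+1)\val(J)\}-h.$$
For $M_0$ large these give the first inequality. The last assertion of Lemma \ref{formal} lifts to a fixed identity showing that
$$\Phi_0^z-\beta_zU^j\in(\Phi_1^z,\dots,\Phi_r^z)+(J,U)^{j+1}\quad\hbox{in }A_{tz}[U].$$
Substituting $U=u$ and using (\ref{err}) gives the second inequality.\fin

\section{A projection and some auxiliary curves}
Let $C$ be as in Theorem \ref{main}, of degree $d$ and genus $g$. Let $X\subset\ba^{n+1}$ be its cone, and put $r=n-2\geq2$. A plane curve is a complete intersection, so we assume that $C$ is not planar. Equations found over an extension of $K$ can be specialized to $K$, so we also assume that $K$ is uncountable.

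\subsection{The centre of projection}
For $o\in C$ put $\Mcal=\Ocal_C(1)(-o)$, and let $\psi:C\to\bp^{n-1}$ be the projection from $o$, so that $\psi^*\Ocal(1)=\Mcal$. We choose $o$ such that:
\begin{itemize}
\item $\psi$ is unramified, and its fibre over $\psi(o)$ is the reduced point $o$;
\item the powers of $\xi=\Ocal((d-1)o)\otimes\Mcal^{-1}$ are Zariski dense in $\Pic^0(C)$.
\end{itemize}
The first condition holds for general $o$ by a theorem of Kaji \cite{ka}: in characteristic zero, a general tangent line of a smooth non-planar curve does not meet the curve again. The second holds for very general $o$. Indeed the classes $\xi$ generate $\Pic^0(C)$ as $o$ varies, and this group has only countably many closed subgroups. Note that $\{\xi^e:e\geq e_0\}$ is then dense for every $e_0$.

The curve $C_1=\psi(C)$ has degree $d-1\geq2$ and may be singular. Let $H=\{t=0\}\simeq\bp^r$ be a general hyperplane of $\bp^{n-1}$. Put $Q=C_1\cap H$, which we also regard as a subset of $C\setminus\{o\}$. On $H$ take general forms $f_1,\dots,f_r$ of the same large degree vanishing on $Q$, and general linear forms $\lambda_0,\dots,\lambda_r$. By Bertini's theorem the forms $p_i=f_i\lambda_i$, $1\leq i\leq r$, define a reduced finite set $\tilde Q\supset Q$. As $r\geq2$, no point of $\tilde Q\setminus Q$ lies on the cone over $C_1$ with vertex $\psi(o)$.

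We call the points of $V(f_1,\dots,f_r)$ {\it good}, and the other points of $\tilde Q$ {\it bad}. No $\lambda_i$ vanishes at a good point. Fix $s_1,s_2\geq2g+1$ with
$$s=s_1+s_2\equiv1\pmod d.$$
Since the degree of the $f_i$ is large, we can write $\tilde Q=Q\sqcup\{P_1,\dots,P_s\}\sqcup Q_0$, where the $P_i$ are good and $Q_0$ contains a good point. The set $Q_0$ contains all the bad points, so it spans $H$. Let $d_0$ be its cardinality.

\subsection{The auxiliary curves}
Fix $q_*\in Q$. Let $\Bcal$ be an irreducible component of the set of $(q_1,\dots,q_s)\in C^s$ such that
\begin{equation}\label{canon}
\omega_C(o+q_1+\dots+q_s)\simeq\Ocal((2g-1+s)q_*).
\end{equation}
Until the end of Section 5 we work over an algebraic closure $\Omega$ of $K(\Bcal)$, and $(q_1,\dots,q_s)$ is the generic point of $\Bcal$. We put $q_0=o$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item For $1\leq i<l\leq s$ the point $(q_i,q_l)$ is generic in $C\times C$.
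\item If $a\neq a'$ are integers, the class of $a\sum_{1\leq i\leq s_1}q_i+a'\sum_{i>s_1}q_i$ is generic in its component of $\Pic(C)$.
\end{enumerate}
\end{lemma}

\demo The set defined by (\ref{canon}) is finite and flat over a complete linear system of dimension $s-g$. The fibres of its projection to $C\times C$ have dimension $s-2-g$. This proves 1.

For 2, consider the map $C^s\to\Pic(C)\times\Pic(C)$ given by the sum and by the weighted sum. A covector $(\omega,\omega')$ kills the image of its differential only if $\omega+a\omega'$ vanishes at $q_1,\dots,q_{s_1}$ and $\omega+a'\omega'$ vanishes at the other $s_2$ points. The points are distinct, so $\omega=\omega'=0$. Hence the map is smooth at $(q_1,\dots,q_s)$, and its second component is dominant on $\Bcal$.\fin

For $i\geq1$ let $\Lambda_i$ be the line through $P_i$ and $\psi(q_i)$. The projection from $P_i$ is birational on $C_1$, because its fibre through $\psi(o)$ is one reduced point. In particular $C_1$ lies in no plane through $P_i$. By Lemma \ref{generic} the lines $\Lambda_i$ are disjoint, and $\Lambda_i$ meets $C_1$ only at the smooth point $\psi(q_i)$, with a different tangent.

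Represent the points $P\in Q_0$ by vectors, and let $\Lambda_0$ be the rational curve parametrized in the chart $t=1$ by
$$z\longmapsto\psi(o)+\sum_{P\in Q_0}\frac{c_P}{z-z_P}\,P,$$
with distinct constants $z_P$ and general constants $c_P$. It has degree $d_0$ and meets $H$ transversally in $Q_0$. Since $Q_0$ spans $H$, identifying two given parameters (possibly infinitely near) imposes $n-1\geq3$ conditions on the $c_P$. Meeting a given curve at a given finite parameter imposes $n-2\geq2$ conditions. So $\Lambda_0$ is smooth, it misses the other $\Lambda_i$, and it meets $C_1$ only at $\psi(o)$, with a general tangent.

Let $\hat C=C\cup\Lambda_0\cup\dots\cup\Lambda_s$ be the nodal curve in which $\Lambda_i$ is attached to $C$ at $q_i$. Its dual graph is a tree. The map $\psi$ extends to an unramified map $\hat C\to\bp^{n-1}$, which is an embedding except over the singular points of $C_1$. Its hyperplane section by $H$ is $\tilde Q$.

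\subsection{Separating the branches}
Write $S=\Omega[x_1,\dots,x_n,w]$, where the $x_i$ vanish at $o$, and $A=\Omega[x_1,\dots,x_n]$. The $w$-axis $\gamma$ lies in $X$. Let $\hat\Ccal\to\hat C$ be the pullback of the $\gm$-bundle $\ba^n\setminus0\to\bp^{n-1}$. Let $\Ccal$ be its part over $C$, and call its fibre $\rho_q$ over $q$ a {\it ray}. The coordinate $w$ defines a rational function $\zeta$ on $\Ccal$, homogeneous of degree $1$, whose only pole is a simple pole along $\rho_o$. The map $(x,\zeta)$ identifies $\Ccal\setminus\rho_o$ with $X\setminus\gamma$.

\begin{lemma}\label{shear}
One can choose the coordinates $x_i$ and a form $\ell\in\Omega[x_2,\dots,x_n]$ of positive degree such that:
\begin{enumerate}
\item $t$ is a combination of $x_2,\dots,x_n$, and $x_2,\dots,x_n$ have no common zero on $\hat C$;
\item the function $\eta$, equal to $\zeta\ell$ on $\Ccal$ and to $0$ over the $\Lambda_i$, is regular on $\hat\Ccal$, and $d\eta=\sum_{i\geq2}c_i\,dx_i$, where $\eta$ and the $c_i$ are divisible by $t$ and vanish over the $\Lambda_i$;
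\item $\varphi=(x_1+\eta,x_2,\dots,x_n):\hat\Ccal\to\ba^n\setminus0$ is a closed embedding.
\end{enumerate}
\end{lemma}

\demo Let $(1:0:\dots:0)$ be a general point of $H$. As $\dim H\geq2$, it is not on $\psi(\hat C)$, nor on a tangent line of a branch of $C_1$, nor on a cone over $\psi(\hat C)$ whose vertex is $\psi(o)$ or a singular point of $C_1$. So $\psi_1=(x_2:\dots:x_n)$ is defined on $\hat C$, and it is unramified and birational on $C$. Over the image of a singular point of $C_1$ it has the same fibre as $\psi$.

Choose a form $\ell_1(x_2,\dots,x_n)$, divisible by $t$, which is nonzero at the images of the singular points of $C_1$, and which vanishes on the $\Lambda_i$ and on all the other fibres of $\psi_1|_C$ having more than one point. On the affine set $\{\ell_1\neq0\}\subset\Ccal$, the form $d\zeta$ is a combination of $dx_2,\dots,dx_n$. So 2 holds when $\ell$ is a high power of $\ell_1$. It follows that $\varphi$ is unramified.

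Two distinct points with the same $x_2,\dots,x_n$ are separated by $x_1+\eta$. Indeed, if $\ell=0$ at these points, then $\eta=0$ and the values of $x_1$ differ. If $\ell\neq0$, the values of $x_1$ agree and those of $\zeta$ differ. Finally $\varphi$ is finite, because $(x_2,\dots,x_n):\hat\Ccal\to\ba^{n-1}\setminus0$ is finite and $x_1+\eta$ is integral over the ideal $(x_2,\dots,x_n)$.\fin

We put $Y=\varphi(\Ccal)\cup\{0\}$ and $\hat Y=Y\cup Z_0\cup\dots\cup Z_s$, where $Z_i$ is the cone over $\Lambda_i$. We identify $\hat Y\setminus0$ with $\hat\Ccal$, and ``homogeneous'' refers to the action of $\gm$ on $\hat\Ccal$.

Consider the formal neighbourhood of a ray in a component of $\hat\Ccal$. The units of a ray are monomials. So a unit times a power of a local equation of the ray has the same leading term as a homogeneous rational function. We call the degree of the latter its {\it degree}. This applies in particular to polar parts.

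\section{Equations of the projected surface}
\begin{proposition}\label{hatY}
There are an integer $k\geq1$ and a system $G$ in $A$ with $V(G)=\hat Y$ such that:
\begin{enumerate}
\item $G'$ generates $I(\hat Y)$ along $\hat Y_t$;
\item for $q\in\tilde Q$, the system $G$ is simple along $\rho_q$, of some order $j_q$. Its polar part has a pole of order $k(\mu_q-1)$, with $\mu_q$ even and positive, and has degree $\equiv k$ modulo $j_q$;
\item if $q$ is good, then $\mu_q=2$ and $j_q$ divides $k$.
\end{enumerate}
\end{proposition}

\demo {\it Equations on $H$.} For $L'\gg L\gg0$, with $L'$ even, put
$$E_i=p_i\lambda_i^{L}+p_{i+1}\lambda_0^{L}\quad(1\leq i<r),\qquad E_r=f_r^2\lambda_r^{L'}.$$
The zero set of these forms is $\tilde Q$. At $q\in\tilde Q$ the $p_i$ are local coordinates and $\lambda_0\neq0$, so $dE_1,\dots,dE_{r-1}$ are independent. Let $\mu_q$ be the order of $E_r$ at $q$ on the smooth curve $E_1=\dots=E_{r-1}=0$. It is even, and it equals $2$ if $q$ is good. Also $dE_r=0$ at $q$.

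{\it Conormal sections.} Let $\Ecal$ be the conormal bundle of the unramified map $\psi$ on $\hat C$. It has rank $r$ and determinant $\omega_{\hat C}^{-1}(-n)$, and its fibre at $q\in\tilde Q$ is the cotangent space of $H$. For $i<r$ take general sections $\bar G_i$ of $\Ecal(\deg E_i)$ with the values $dE_i$ on $\tilde Q$. They are everywhere independent, since dependence is a condition of codimension $2$. Let $\Qcal$ be the quotient line bundle of $\Ecal$.

The bundle $\Qcal(\deg E_r)$ has a section with divisor $\sum_{q\in\tilde Q}\kappa_qq$, where all $\kappa_q\geq1$, and $\kappa_q=1$ if $q$ is bad. On $C$ this follows from (\ref{canon}). On $\Lambda_i$ it follows because $\Lambda_i$ is rational and contains a good point. The sections can be glued because the dual graph is a tree. By Serre vanishing this section lifts to a section $\bar G_r$ of $\Ecal(\deg E_r)$ divisible by $t$.

{\it Lifting.} The pullback of $\Ecal$ to $\hat\Ccal$ is the bundle of relations $\sum b_i\,dx_i=0$. With the $c_i$ of Lemma \ref{shear}, the substitution $b_i\mapsto b_i-c_ib_1$ $(i\geq2)$ identifies it with the conormal bundle of $\hat Y\setminus0$. This substitution is the identity where $t=0$. We get two maps
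$$I(\hat Y)\longrightarrow{\bf E}=\bigoplus_iH^0(\Ecal(i)),\qquad I(\hat Y)\longrightarrow(p_1,\dots,p_r)\subset A/(t),$$
whose cokernels are finitely generated and supported at the origin. In particular the image of the first contains ${\bf E}_{\geq e}$ for some $e$. For $L,L'$ large, $E_i$ lifts to $(x_1,\dots,x_n)^{e+1}I(\hat Y)$. The image of this lift in ${\bf E}$ agrees with $\bar G_i$ where $t=0$, so it differs from $\bar G_i$ by an element of $t{\bf E}_{\geq e}$. After a correction by an element of $tI(\hat Y)$, we obtain $G_i\in I(\hat Y)$ with image $\bar G_i$ and with $G_i\equiv E_i$ modulo $t$. Then 1 holds, and $V(G',t)\subset\hat Y$.

{\it The last equation.} By 1, $\hat Y_t$ is open and closed in the scheme $V(G')_t$. Let $\chi$ be the idempotent equal to $0$ on $\hat Y_t$ and to $1$ on its complement. Let $k$ be a large common multiple of the $\kappa_q$, so that $t^k\chi$ is represented by some $G_0\in A$. Then $V(G)=\hat Y$.

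{\it Local form.} Fix $q\in\tilde Q$, and write $\kappa,\mu$ for $\kappa_q,\mu_q$. Along $\rho_q$ put $y_i=G_i$ for $i<r$. Let $y$ be an element of the ideal of $\hat Y$ lifting a homogeneous local generator of $\Qcal$ of degree $1$. Modulo the $y_i$ we have $G_r=yv$. Here $v$ is a unit times $t^\kappa$ on $y=0$, and a unit times $y^{\mu-1}$ on $t=0$. Since $\kappa=1$ or $\mu=2$, we can write
$$v=\theta_1t^\kappa-\theta_2y^{\mu-1}$$
with units $\theta_1,\theta_2$. Put $j_q=k(\mu-1)/\kappa$ and $\theta=(\theta_2/\theta_1)^{k/\kappa}$. Then $\theta y^{j_q}$ equals $0$ on $y=0$ and $t^k$ on $v=0$. As $t$ is a nonzerodivisor modulo $G'$, we get $G_0\equiv\theta y^{j_q}$. So $G$ is simple. Its polar part has a pole of order $\kappa j_q=k(\mu-1)$, and its degree is congruent to $\deg\theta$ modulo $j_q$.

If $q$ is good, $j_q=k/\kappa$ divides both $\deg\theta$ and $k$. Let $q$ be bad. The homogeneity of the $\bar G_i$ gives $\deg\theta_1=\deg E_r-2$, and that of the $E_i$ gives $\deg\theta_2=\deg E_r-\mu$. So $\deg\theta=k(2-\mu)=k-j_q$.\fin

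We now remove the cones $Z_i$. Each of them leaves a simple ray on $Y$, whose order we can vary.

\begin{proposition}\label{propY}
There is an integer $k_0\geq1$ with the following property. Let $\delta_0,\dots,\delta_s$ be sufficiently large integers congruent to $k$ modulo $k_0$, and put
$$a_0=d_0\delta_0+k\sum_{q\in Q_0}(\mu_q-1),\qquad a_i=\delta_i+k\quad(i\geq1).$$
Then there is a system $F$ in $A$ with $V(F)=Y$ near $Y$, such that:
\begin{enumerate}
\item for $q\in Q$, $F$ is simple along $\rho_q$ of order $j_q$, and its polar part has a pole of order $k$ and degree divisible by $j_q$;
\item for $0\leq i\leq s$, $F$ is simple along $\rho_{q_i}$ of order $a_i$, and its polar part has a pole of order $a_i$ and degree $\equiv\delta_i$ modulo $a_i$;
\item along the rest of $Y\setminus0$, $F'$ generates $I(Y)$.
\end{enumerate}
\end{proposition}

\demo Put $I=I(Y)$ and $J=I(\bigcup Z_i)$. Then $Z=V(J)\setminus Y$ is a disjoint union of copies of $\ba^1\times\gm$. On $Z_i$ let $\beta$ be a homogeneous rational function of degree $k$, with a pole of order $k(\mu_q-1)$ along $\rho_q$ for $q\in\tilde Q\cap\Lambda_i$, and with no other zeros or poles outside $\rho_{q_i}$. It exists because $\Lambda_i$ is rational. The quotient of $\beta$ by the polar part of $G$ restricts on $\rho_q$ to a monomial of degree divisible by $j_q$. So a), b), c) hold, with $\Ncal$ trivial and $j$ a common multiple of the $j_q$.

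By the Nullstellensatz there are $e\geq1$ and $z_0,\dots,z_s\in I$ such that $z_i$ vanishes on $Z_l$ for $l\neq i$, and $z_i|_{Z_i}$ is homogeneous of degree $e$ with zero set $Z_i\cap Y$. Put $k_0=je$, write $\delta_i=k+k_0M_i$, and let $F$ be given by Lemma \ref{subst} for
$$u=\sum_iz_i^{M_i}.$$
As $u$ has no zeros on $Z$, we have $V(F)=Y$ near $Y$. As $F-G$ lies in a high power of $I$, we get 3, and 1 follows from Remark \ref{stable}.

For 2 we work in the completion along $\rho=\rho_{q_i}$. There
$$I=(y_1,\dots,y_{r-1},y),\quad J=(y_1,\dots,y_{r-1},v_0),\quad (G')=(y_1,\dots,y_{r-1},yv_0).$$
Since $F\equiv G$ modulo $I^3$, we have $(F')=(y_1',\dots,y_{r-1}',yv)$ with $y_l'\equiv y_l$ and $v\equiv v_0$ modulo $I^2$. On the smooth formal surface $\Sigma=V(y_1',\dots,y_{r-1}',v)$, the function $F_0$ vanishes only along $\rho$. It also vanishes on $Y$. So $F_0\equiv\theta y^a$ modulo $F'$, with $\theta$ a unit, and $F$ is simple of order $a$.

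Apply Lemma \ref{subst}.2 to the order of vanishing along $\rho$ on $\Sigma$. The first inequality shows that $\Sigma$ and $Z_i$ agree to high order along $\rho$. So the fixed functions $\beta_z$ and $z_i$ have the same leading terms on $\Sigma$ as on $Z_i$. For $l\neq i$ we have $z_l\in J$ along $\rho$, so $\val(z_l^{M_l})\geq2\val(J)$, and these terms do not affect the leading term of $u$. By the second inequality, $F_0|_\Sigma$ has the same leading term as $(\beta z_i^{jM_i})|_{Z_i}$. The latter is homogeneous of degree $\delta_i$. Counting its zeros and poles on $\Lambda_i$, we see that it vanishes to order $a_i$ along $\rho$. Hence $a=a_i$ and $\deg\theta\equiv\delta_i$ modulo $a_i$, which gives 2.\fin

\section{Arithmetical rank of curves}
The next lemma will provide the roots required by hypothesis c).

\begin{lemma}\label{arith}
In Proposition \ref{propY} the $\delta_i$ can be chosen so that $a_1=\dots=a_{s_1}\neq a_{s_1+1}=\dots=a_s$, and so that there are multiples $b,m$ of $k$ with
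$$m=(d-1)(b+k)+\sum_{i=0}^sa_i,\qquad b+m\equiv\delta_0\pmod{a_0},$$
$$m\equiv0\quad\hbox{and}\quad b\equiv\delta_i\pmod{a_i}\qquad(i\geq1).$$
\end{lemma}

\demo Let $\Pi$ be a large multiple of $dd_0s_1s_2k_0$. The numbers $\alpha=1+\Pi$ and $\alpha'=1+2\Pi$ are prime to each other and to $\Pi$. Put $\sigma=s_1\alpha+s_2\alpha'$, which is prime to $\alpha\alpha'$. Take $\delta_i=k(2\alpha-1)$ for $1\leq i\leq s_1$, $\delta_i=k(2\alpha'-1)$ for $i>s_1$, and $\delta_0=k(1+2\Pi\nu)$. Then $a_i$ is $2k\alpha$ or $2k\alpha'$ for $i\geq1$, and
$$a_0=2k\alpha_0,\qquad\alpha_0=d_0\Pi\nu+\frac12\sum_{q\in Q_0}\mu_q.$$
Choose $\nu$ large such that $\alpha\alpha'$ divides $\sigma+\alpha_0$. Then $\alpha_0$ is prime to $\alpha\alpha'$. Since $s\equiv1$ modulo $d$, the number $\sigma-1-\Pi\nu$ is divisible by $d$. So there is a multiple $b_1$ of $\alpha\alpha'$ with
$$db_1+\sigma-1-\Pi\nu\equiv0\pmod{\alpha_0}.$$
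Now take $b=k(2b_1-1)$ and $m=2k((d-1)b_1+\sigma+\alpha_0)$.\fin

\noindent{\bf Proof of Theorem \ref{main} \ } We make the choices of Lemma \ref{arith}, and take $F$ from Proposition \ref{propY}. After the automorphism $x_1\mapsto x_1+w\ell$ of $\ba^{n+1}$ we have $X\subset Y\times\ba^1$, and $V(F)=Y\times\ba^1$ near $X$. Put $I=I(X)$ and
$$Z=(Y\times\ba^1)\setminus X=\{(p,w)\in\Ccal\times\ba^1:\ w\neq\zeta(p)\}.$$
Let $D_q\subset Z$ be the divisor over $q\in C$. In particular $D_o=\rho_o\times\ba^1$.

{\it Step 1: $Z$ is affine.} It is a $\gm$-bundle over the complement of two curves in the ruled surface compactifying $\Mcal$. These curves are the section at infinity $C_\infty$, with $C_\infty^2=1-d$, and the closure $C_\zeta$ of the graph of $\zeta$. The section $C_\zeta$ meets $C_\infty$ once, so it is ample \cite[V.2.20]{h3}. Hence $C_\zeta\cup C_\infty$ is the support of an ample divisor. This is where we use that the centre of projection lies on $C$.

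{\it Step 2: the hypotheses of Section 2.} Put $\Delta=k\sum_{q\in Q}q+\sum_{i=0}^sa_iq_i$, and let $j$ be a common multiple of $k$ and the $a_i$. By Lemma \ref{arith} there is $\Ncal\in\Pic^0(C)$ with
$$\Ncal^j\otimes\Mcal^b\simeq\Ocal(mo-\Delta).$$
By Lemma \ref{generic}, $\Ncal$ is a generic point of $\Pic^0(C)$ over $K$. Let $\sigma_0$ be a rational section of $\Ncal^j\otimes\Mcal^b$ with divisor $mo-\Delta$. Then
$$\beta=\sigma_0\,(w-\zeta)^m$$
is a rational section of $\Ncal^j$ on $Z$, whose divisor is the pullback of $-\Delta$.

For $q$ in the support of $\Delta$, the system $F$ is simple along $D_q$, and its polar part $\pi_q$ has the same pole as $\beta$. Trivialize $\Ncal$ at $q$, and let $x$ be a coordinate of degree $1$ on $\rho_q$. Up to a constant, the restriction of $\beta/\pi_q$ to $D_q$ is
$$x^{\,b-\deg\pi_q}(w-\zeta)^m\quad\hbox{if }q\neq o,\qquad x^{\,b+m-\deg\pi_q}\quad\hbox{if }q=o.$$
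By Proposition \ref{propY} and Lemma \ref{arith} these exponents are divisible by the order of $F$ along $D_q$. For the element called $t$ in b), take any nonzero homogeneous function on $\Ccal$ vanishing over $\Delta$. Its other zeros are covered by Remark \ref{stable}.1. So a), b), c) hold for $Z$, $F$ and $\Ncal$.

{\it Step 3: equations with parameters.} The $S$-module
$${\bf N}=\Big(\bigoplus_iH^0(\Ncal^{-1}\otimes\Mcal^i)\Big)[w]$$
is finitely generated. Its generators $\nu_i$ generate $\Ncal^{-1}$ on $Z$. Let $M=M_0$ be given for them by Lemma \ref{subst}, and put $\Lcal=\Ncal^{-1}(-Mo)$. Multiplication by $(w-\zeta)^M$ gives a map
$$\bigoplus_iH^0(\Lcal\otimes\Mcal^i)\longrightarrow{\bf N}/I^M{\bf N}.$$
It vanishes outside $\gamma$, because $w-\zeta$ is a local equation of $X\setminus\gamma$ in $\Ccal\times\ba^1$. Its source is a finitely generated graded $\Omega[x_2,\dots,x_n]$-module. So the map is zero in every large degree $e$. Fix such an $e$ with $(e-1)(d-1)-M>2g-2$, and a basis $c_1,\dots,c_l$ of $H^0(\Lcal\otimes\Mcal^e)$.

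Adjoin variables $T_1,\dots,T_l$, and apply Lemma \ref{subst} to the section $(w-\zeta)^M\sum T_ic_i\in I^M{\bf N}[T]$. On $Z$, $(w-\zeta)^M$ is a nowhere vanishing section of $\Ocal(Mo)$. So we get a system $F^*$ in $I\,S[T]$ with the following property:
\begin{quote}
$(*)$ near $X\times\ba^l$, every zero of $F^*$ lies in $X\times\ba^l$, or is a point of $Z\times\ba^l$ at which the section $\sum T_ic_i$ of $\Lcal$ vanishes.
\end{quote}

{\it Step 4: specialization.} The coordinates $x_i$, the form $\ell$, the bundle $\Ncal$, the $c_i$, the system $F^*$ and the neighbourhood in $(*)$ are all defined over a finitely generated $K$-subalgebra of $\Omega$. Let $\Bcal'$ be its spectrum. By constructibility and base change, the following facts persist at the $K$-points of a dense open subset of $\Bcal'$: Lemma \ref{shear} and $(*)$ hold, $F^*$ vanishes on $X\times\ba^l$, and the $c_i$ form a basis. The integers $M$ and $e$ are fixed.

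The map $\Bcal'\to\Pic^0(C)$ given by $\Ncal^{-1}$ is dominant. By the choice of $o$, there is a $K$-point of this open subset at which $\Ncal^{-1}\simeq\xi^{e'}$ for some $e'\geq\max\{e,M\}$. We specialize to this point, and work over $K$ from now on.

Put $m'=(d-1)e'$. Then $\Ncal^{-1}\otimes\Mcal^{e'}$ has a section $\sigma_1$ with divisor $m'o$, and
$$\sigma_1\,(w-\zeta)^{m'-M}$$
is a nowhere vanishing section of $\Lcal$ on $Z$. It is a polynomial in $w$ with coefficients in $\bigoplus_{i\geq e}H^0(\Lcal\otimes\Mcal^i)$. Since $H^1(\Lcal\otimes\Mcal^{e-1})=0$, the base point free pencil trick shows that the $c_i$ generate this module over $K[x_2,\dots,x_n]$. So our section equals $\sum t_ic_i$ for some $t_i\in K[x_2,\dots,x_n,w]$. Substitute $T_i=t_i$ in $F^*$. By $(*)$ we obtain $n-1$ polynomials $h_1,\dots,h_{n-1}\in I$ whose zero set equals $X$ near $X$.

{\it Step 5: the remaining zeros.} We can write $(h_1,\dots,h_{n-1})=\fa\cap\mathfrak b$, with $\sqrt\fa=I$ and $\fa+\mathfrak b=S$. Hence $\fa=(h_1,\dots,h_{n-1})+\fa^2$. For such an ideal, Boraty\'nski's theorem (\cite{bo}; see \cite[Theorem 1.1]{ma}) states that
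$$(h_1,\dots,h_{n-2})+\fa^{(n-2)!}$$
is a quotient of a projective module of rank $n-1$. This module is free by the Quillen--Suslin theorem, and the displayed ideal has radical $I$. So $\ara(I)\leq n-1=\hut(I)$.\fin

\section{Varieties of higher dimension}
\noindent{\bf Proof of Theorem \ref{higher} \ } We use induction on $e=\dim W$, the case $e=1$ being Theorem \ref{main}. Let $e\geq2$, put $J=I(W)$, and let $X$ be the cone over $W$.

We first find a form $t$ cutting out a smooth divisor $W_1\subset W$, and $y_1,\dots,y_{n-2}\in J$ such that $V(y)=X$ near $X_t$.
\begin{itemize}
\item Let $e\geq3$. Then $n-2$ general forms of large degree in $J$ generate the conormal bundle outside a smooth curve. A general hypersurface of large degree containing this curve has smooth intersection with $W$, because $e>2$ \cite{ak}.
\item Let $e=2$. The conormal bundle has rank greater than $2$, so it surjects onto $\omega_W(a)$ for large $a$. Ferrand's construction \cite{f1} gives a locally complete intersection double structure on $W$. Its conormal bundle, restricted to $W$, has rank $n-2$ and determinant $\Ocal_W(a-n-1)$. Now $n-3$ general sections of a high twist of this bundle are independent outside a finite set. Take $t$ general of large degree through this set. The bundle is then free on the affine set $W_t$, and we lift a basis.
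\end{itemize}

The variety $W_1$ is connected, so by induction its cone is $X_1=V(f_1,\dots,f_{n-1})$. We have $n-2>e+1=\dim X$. So, after adding general constant multiples of $f_{n-1}$ to the other $f_i$, we may assume that $X\cap V(f_1,\dots,f_{n-2})=X_1$. For large $L$, both $t^L$ and $f_{n-1}^L$ lie in $(f_1,\dots,f_{n-2})+J$. Hence we can replace $f_{n-1}$ by a polynomial $p$ which is congruent to $f_{n-1}^L$ modulo $(f_1,\dots,f_{n-2})$, and to $t^L$ modulo $J$. A power of each $f_i$ lies in $J+(p)$. So we may also assume that $f_1,\dots,f_{n-2}\in J$, and still $X_1=V(f_1,\dots,f_{n-2},p)$.

Put $G_i=py_i+f_i^{L'}$ for $1\leq i\leq n-2$, with $L'$ large. Along $X_p$ we have $f_i^{L'}\in J\cdot(y)$, so $(G')=(y)$ there. Thus $X_p$ is open and closed in $V(G')_p$. Let $\chi$ be the idempotent vanishing exactly on $X_p$, and let $G_0\in S$ represent $p^k\chi$ for some $k$. Then $G_0\in J$, $V(G)_p=X_p$ and $V(G',p)=X_1$. Hence $V(G)=X$, and $\ara(J)\leq n-1$.

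Finally, Ogus \cite[Theorem 4.4]{og} proved that $\cd(J)\leq n-2$ forces the first de Rham cohomology group of $W$ to vanish. This gives the last assertion.\fin

\begin{remark}{\rm
\begin{enumerate}
\item The curve in Theorem \ref{main} may be degenerate. So, if $I$ is the ideal of a smooth connected curve in $\bp^3$ and $u$ is a new variable, then $(I,u)$ is generated up to radical by three polynomials.
\item If $C$ is not arithmetically Cohen--Macaulay, then $S/I(C)$ has projective dimension $n$. In contrast with the ideals of \cite{mo}, its arithmetical rank is then smaller than its projective dimension.
\item The hypothesis $n\geq4$ is needed in Section 3, in particular to separate the branches of the projection. Homogeneity is lost in Lemmas \ref{subst} and \ref{shear}. New arguments would be needed to treat $\bp^3$, or to obtain homogeneous equations.
\end{enumerate}}
\end{remark}

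\end{document}
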